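\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Polynomial bounds for the energy-critical NLS]
{Polynomial spacetime bounds for the radial defocusing energy-critical
nonlinear Schr\"odinger equation in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that radial solutions of energy $E\geq 1$ to the defocusing cubic
nonlinear Schr\"odinger equation on $\R\times\R^4$ obey
$\iint|u|^6\,dx\,dt\lesssim E^{5/3}$. The exponent cannot be lowered below
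$5/4$. The proof rests on a Morawetz inequality that scales like the energy.
It also gives global regularity and scattering, for large radial data, for a
logarithmically supercritical equation.
\end{abstract}

\maketitle

\section{Introduction}

We consider the defocusing energy-critical nonlinear Schr\"odinger equation in
four space dimensions,
\begin{equation}\label{nls}
\begin{cases}
iu_t+\Delta u=|u|^2u\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
for a function $u:\R\times\R^4\to\C$. The flow conserves the energy
\[
E(u)=\int_{\R^4}\Bigl(\tfrac12|\nabla u(t,x)|^2+\tfrac14|u(t,x)|^4\Bigr)dx .
\]
The equation, the energy, and the $L^6_{t,x}$-norm are all invariant under the
scaling $u\mapsto\lambda^{-1}u(\lambda^{-2}t,\lambda^{-1}x)$.

In every dimension $n\geq3$, finite-energy solutions of the defocusing
energy-critical equation are global and obey
\begin{equation}\label{CE}
\int_\R\int_{\R^n}|u(t,x)|^{\frac{2(n+2)}{n-2}}\,dx\,dt\leq C(E(u)).
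\end{equation}
For radial data this is due to Bourgain \cite{Bourgain} when $n=3,4$ (see also
Grillakis \cite{Grillakis}) and to Tao \cite{TaoRadial} in general. The symmetry
assumption was removed by Colliander, Keel, Staffilani, Takaoka, and Tao
\cite{CKSTT} for $n=3$, by Ryckman and Visan \cite{RV} for $n=4$, and by Visan
\cite{Visan} for $n\geq5$.

These papers leave open the size of $C(E)$, and in particular whether it grows
polynomially. Induction on energy yields towers of exponentials or worse. The
concentration-compactness method (see \cite{KV}, and \cite{SuZhao} for a recent
instance) yields no explicit bound. For radial data, the best bound in the
literature known to us is Tao's $C(E)\leq C\exp(CE^C)$ from \cite{TaoRadial}.
The losses have a common source, which is discussed in the introduction of
\cite{Visan}. The available Morawetz inequalities scale below the energy. They
must therefore be localized in space or in frequency, and the localized
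estimates must then be iterated over many scales.

Our main goal is to prove a Morawetz inequality for radial solutions of
\eqref{nls} that has the scaling of the energy and controls the $L^6_{t,x}$-norm
directly. It shows that the growth is polynomial.

\begin{theorem}\label{main}
Let $u_0\in\dot H^1(\R^4)$ be radial, with energy $E$. Then the solution of
\eqref{nls} is global and
\begin{equation}\label{mainbound}
\int_\R\int_{\R^4}\Bigl(|u(t,x)|^6+\frac{|\nabla u(t,x)|^2}{|x|^2}\Bigr)dx\,dt
\leq C E(1+E)^{2/3},
\end{equation}
where $C$ is an absolute constant. On the other hand, there are radial solutions
of arbitrarily large energy $E$ for which $\iint|u|^6\,dx\,dt\geq C^{-1}E^{5/4}$.
\end{theorem}

The second term in \eqref{mainbound} is a nonlinear version of the smoothing
estimate of Kato and Yajima \cite{KY}. It gives control of all Strichartz norms.

\begin{corollary}\label{strich}
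Let $u$ be a radial solution of \eqref{nls} with energy $E\geq1$. Then
$\|\nabla u\|_{L^\infty_tL^2_x\cap L^2_tL^4_x}\lesssim E^{17/12}$, and there
exist $u_\pm\in\dot H^1(\R^4)$ such that
$\|u(t)-e^{it\Delta}u_\pm\|_{\dot H^1}\to0$ as $t\to\pm\infty$.
\end{corollary}

The growth of $C(E)$ governs how far one can go past the critical equation. Tao
\cite{TaoLog} proved global regularity for a radial wave equation that is
supercritical by a logarithm. For the radial Schr\"odinger equation in dimensions
three and four, Roy \cite{Roy} treated nonlinearities that are supercritical by a
small power of $\log\log|u|$. In the opposite direction, smooth solutions blow up
for certain supercritical powers \cite{MRRS,BCGS}. We pass from the iterated
logarithm to a single one.

\begin{theorem}\label{logthm}
Let $0<c<\frac12$ and let $u_0\in H^3(\R^4)$ be radial. Then
\begin{equation}\label{lognls}
iu_t+\Delta u=|u|^2u\,\log^c(e+|u|^2),\qquad u(0)=u_0,
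\end{equation}
has a unique global solution $u\in C(\R;H^3)$. It obeys
\[
\|u\|_{L^\infty_tH^3_x}+\|u\|_{L^6_{t,x}}\leq C(c,\|u_0\|_{H^3}),
\]
and it scatters in $H^3$ in both time directions.
\end{theorem}

Both radial symmetry and the cubic power are used in an essential way. We do not
obtain polynomial bounds for general data, nor for the energy-critical powers in
dimensions $n\neq4$. We also do not determine the optimal exponent in
$[\frac54,\frac53]$.

\subsection{Outline of the proof of Theorem \ref{main}}

For the equation $iu_t+u_{xx}=|u|^2u$ on the line, the conservation law that
follows mass, momentum, and energy in the hierarchy of Zakharov and Shabat
\cite{ZS} has density $\Im(\bar u_xu_{xx})+\frac32|u|^2\Im(\bar uu_x)$. We treat
this density as Lin and Strauss \cite{LS} treat the momentum. For radial $u$ on
$\R^4$ and $r=|x|$, set
\[
Z(u)=\int_{\R^4}r\Bigl(\Im(\bar u_ru_{rr})+\tfrac32|u|^2\Im(\bar uu_r)\Bigr)dx .
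\]
This quantity is invariant under scaling. The computation in Section~3 shows that
along smooth radial solutions of \eqref{nls},
\begin{equation}\label{formal}
\frac{d}{dt}Z(u)=2\|\Delta u\|_2^2+3\bigl\|\nabla|u|^2\bigr\|_2^2+2\|u\|_6^6 .
\end{equation}

The last term is the one we wish to integrate. However, $Z$ is not bounded by the
energy; indeed, it grows linearly in time along free solutions. Its quadratic
part is $\langle Du,u\rangle_{\dot H^1}$, where $D$ is the generator of
dilations, and the growth comes from radiation that escapes to large values
of~$D$.

In Section~4 we replace $D$ by $K\arctan(D/K)$ in the quadratic part, and we
truncate $u$ to $|D|\lesssim K$ in the quartic part. The truncation commutes with
scaling, so it singles out no length scale and no frequency. The new functional
is $O(KE)$. Its quadratic part still increases, at a rate that we call $X^2$, and
we show that the errors caused by the truncation are $O(E^{2/3}K^{-1}X^2)$.
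Taking $K\sim E^{2/3}$ gives \eqref{mainbound}. Neither induction on energy nor
the bound \eqref{CE} is used.

Several of these ingredients have precedents. Positive commutators with the
generator of dilations go back to Mourre \cite{Mourre}, and bounded analytic
functions of this generator were used by Soffer \cite{Soffer} for linear
equations. Harrop-Griffiths, Killip, and Visan \cite{HKV} derive local smoothing
from the conservation laws of the cubic equation on the line. Applying an exact
identity to a truncated solution is the idea behind the $I$-method
\cite{Imethod} and the frequency-localized Morawetz inequalities of
\cite{CKSTT,RV,Visan}.

Section~2 contains the local theory and the coordinates in which we work.
Theorem~\ref{main} and Corollary~\ref{strich} are proved in Section~5, and
Theorem~\ref{logthm} in Section~6.

\subsection{Notation}

We write $A\lesssim B$ if $A\leq CB$, and $A\sim B$ if $A\lesssim B\lesssim A$.
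Until Section~6, all such constants are absolute. We normalize Lebesgue measure
on $\R^4$ so that $dx=r^3dr$ on radial functions. We write
$\langle\eta\rangle=(1+|\eta|^2)^{1/2}$ and
$\langle k_1,k_2\rangle=\int_\R k_1\overline{k_2}\,ds$. The Fourier transform on
$\R$ is unitary, and $D=-i\partial_s$ has symbol $\eta$.

To treat \eqref{nls} and \eqref{lognls} together, we fix $0\leq c<\frac12$ and
set
\[
g(\rho)=\log^c(e+\rho),\qquad f(\rho)=\rho g(\rho),\qquad F(z)=f(|z|^2)z .
\]
Thus both equations read
\begin{equation}\label{gen}
iu_t+\Delta u=F(u),
\end{equation}
and \eqref{nls} is the case $c=0$. Primes denote derivatives in $\rho$. We have
$g\geq1$ and $0\leq f'\lesssim g$, and the real derivatives of $F$ satisfy
\begin{equation}\label{Fder}
|\nabla^jF(z)|\lesssim g(|z|^2)|z|^{3-j},\qquad 0\leq j\leq3 .
\end{equation}
The energy of \eqref{gen} is $E=\frac12\int(|\nabla u|^2+V(|u|^2))\,dx$, where
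$V(\rho)=\int_0^\rho f$. In particular,
\begin{equation}\label{coercive}
\|\nabla u(t)\|_2^2+\|u(t)\|_4^4\lesssim E .
\end{equation}

\section{Local theory and logarithmic coordinates}

\subsection{Local theory}

We use the Strichartz estimates of \cite{KT} in dimension four: if
$iw_t+\Delta w=H$ on a time interval containing $t_0$, then on that interval
\begin{equation}\label{Str}
\|w\|_{L^\infty_tL^2_x\cap L^3_{t,x}\cap L^2_tL^4_x}
\lesssim\|w(t_0)\|_2+\|H\|_{L^{3/2}_{t,x}+L^2_tL^{4/3}_x}.
\end{equation}
The following facts are standard; see \cite{CW,Cazenave,TV,KV}.

\begin{lemma}\label{local}
\textup{(i)} For $u_0\in\dot H^1(\R^4)$, equation \eqref{nls} has a unique
maximal solution which lies in $C^0_t\dot H^1_x\cap L^6_{t,x}$ on compact
subintervals of its lifespan. On each such subinterval, the solution depends
continuously on $u_0$ in these norms. If its $L^6_{t,x}$-norm over the whole
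lifespan is finite, then it is global.

\textup{(ii)} Equation \eqref{gen} is locally well-posed in $H^3(\R^4)$, with a
time of existence that depends only on $\|u_0\|_{H^3}$.

\textup{(iii)} In both cases the energy and the mass \textup{(}when
finite\textup{)} are conserved. Radial Schwartz data give solutions that are
radial and Schwartz throughout their lifespan.
\end{lemma}

\subsection{Logarithmic coordinates}

Let $u$ be a radial Schwartz solution of \eqref{gen}. We regard radial functions
as functions of $s=\log r\in\R$, and set
\[
q=e^su,\qquad L=1-\partial_s^2,\qquad N(q)=e^{3s}F(e^{-s}q).
\]
Since $\Delta u=-e^{-3s}Lq$, equation \eqref{gen} becomes
\begin{equation}\label{qeq}
q_t=-ie^{-2s}\bigl(Lq+N(q)\bigr).
\end{equation}
Scaling acts on $q$ by translation in $s$, so $D$ is the generator of dilations.
We have
\[
\|q\|_{H^1(\R)}=\|\nabla u\|_{L^2(\R^4)},\qquad
\|q\|_{L^4(\R)}=\|u\|_{L^4(\R^4)},\qquad
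\int_\R|u_s|^2ds=\int_{\R^4}\frac{|\nabla u|^2}{|x|^2}dx .
\]
Put $a=(1+E)^{1/3}$. From \eqref{coercive} and
$\|q\|_\infty^3\lesssim\|q\|_4^2\|q_s\|_2$, we get
\begin{equation}\label{qbounds}
\|q\|_\infty\lesssim a,\qquad \|q\|_{H^1}+\|q\|_4^2\lesssim E^{1/2}\leq a^{3/2}.
\end{equation}

The weight in \eqref{qeq} suggests the norms
\[
\|k\|_{(\sigma)}:=\|e^{-s}k\|_{H^\sigma(\R)},
\]
for which
\begin{equation}\label{dual}
|\langle k_1,e^{-2s}k_2\rangle|\leq\|k_1\|_{(-\sigma)}\|k_2\|_{(\sigma)}.
\end{equation}
If a symbol $\omega$ is analytic and polynomially bounded on
$|\Im\zeta|\leq2$, and both $k$ and $e^{-s}k$ are Schwartz, then a shift of
contour gives
\begin{equation}\label{shift}
e^{-s}\omega(D)k=\omega(D-i)(e^{-s}k).
\end{equation}

As $u$ is smooth and radial, $u_s$ and all its derivatives are $O(e^{2s})$ as
$s\to-\infty$. They decay faster than any exponential as $s\to+\infty$.
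Moreover,
\begin{equation}\label{Lq}
e^{-s}Lq=-(\partial_s+2)u_s .
\end{equation}
Hence \eqref{shift} applies to $k=Lq$ and to $k=N(q)$. It does not apply to
$k=q$, since $u$ need not vanish at the origin.

\section{A third-order Morawetz identity}

In this section $v$ is a radial function, smooth for $r>0$, and $p=rv$. We assume
that $v$ is bounded, and that for all $j\geq1$,
\begin{equation}\label{class}
\begin{aligned}
\partial_s^jv&=O(e^{2s})&&\text{as }s\to-\infty,\\
|v|+|\partial_s^jv|&=O(e^{-9s})&&\text{as }s\to+\infty.
\end{aligned}
\end{equation}
This ensures that no boundary terms arise below. We write
\[
\rho=|v|^2,\qquad J=\Im(\bar vv_r),\qquad f=f(\rho),\qquad f_r=f'(\rho)\rho_r .
\]
Define
\[
Z_2(p)=\int_0^\infty\Im(\bar v_rv_{rr})\,r^4dr=\langle DLp,p\rangle,
\qquad
Z_4(p)=\frac32\int_0^\infty fJ\,r^4dr .
\]
The two expressions for $Z_2$ agree because $r^2v_r=(\partial_s-1)p$. Let
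$dZ_4(p)[\delta]$ denote the derivative of $Z_4$ at $p$ in the direction
$\delta$. The terms in the derivative of $Z_2+Z_4$ along \eqref{qeq} that involve
the nonlinearity are
\begin{equation}\label{Ndef}
\mathcal N(p):=2\Re\langle DLp,-ie^{-2s}N(p)\rangle
+dZ_4(p)\bigl[-ie^{-2s}(Lp+N(p))\bigr].
\end{equation}
We do not assume that $v$ solves any equation.

\begin{proposition}\label{identity}
Let $\Phi(\rho)=\int_0^\rho\sigma f(\sigma)f'(\sigma)\,d\sigma$. Then
\[
\mathcal N(p)=\int_{\R^4}\bigl(3f'\rho_r^2+6\Phi(\rho)+\mathcal R(v)\bigr)dx,
\]
where
\[
\mathcal R(v)=3(f-\rho f')|v_r|^2
+rf''\rho_r\bigl(\tfrac32J^2-\tfrac18\rho_r^2\bigr).
\]
In the cubic case, $\mathcal R=0$ and $6\Phi(\rho)=2\rho^3$.
\end{proposition}

\begin{proof}
The first term in \eqref{Ndef} is the derivative of $Z_2$ when $v$ moves in the
direction $-ifv$. Set $H=(fv)_r=fv_r+f_rv$. The density $\Im(\bar v_rv_{rr})$
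then has derivative
\[
\Re(\bar Hv_{rr})-\Re(\bar v_rH_r)
=f_r\Re(\bar vv_{rr})-2f_r|v_r|^2-f_{rr}\Re(\bar v_rv).
\]
Now $\Re(\bar v_rv)=\frac12\rho_r$ and
$\Re(\bar vv_{rr})=\frac12\rho_{rr}-|v_r|^2$, while
$f_{rr}=f'\rho_{rr}+f''\rho_r^2$. Therefore the first term in \eqref{Ndef} equals
\begin{equation}\label{first}
\int_{\R^4}\Bigl(-3rf_r|v_r|^2-\tfrac12rf''\rho_r^3\Bigr)dx .
\end{equation}

For the second term, $v$ moves in the direction $i\Delta v-ifv$. The
corresponding derivatives of $\rho$ and $J$ are given by the local conservation
laws for mass and momentum:
\[
\dot\rho=-2J_r-\frac6rJ,\qquad
\dot J=-\frac2{r^3}\bigl(r^3|v_r|^2\bigr)_r+\frac12(\Delta\rho)_r-\rho f_r .
\]
We integrate by parts in each of the four resulting terms:
\begin{align*}
\int_0^\infty f'\dot\rho J\,r^4dr
&=-\int_0^\infty f'\Bigl((J^2)_r+\frac6rJ^2\Bigr)r^4dr
 =\int_{\R^4}(rf''\rho_r-2f')J^2\,dx,\\
-2\int_0^\infty rf\bigl(r^3|v_r|^2\bigr)_r\,dr
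&=\int_{\R^4}(2f+2rf_r)|v_r|^2\,dx,\\
\frac12\int_0^\infty f(\Delta\rho)_r\,r^4dr
&=-\frac12\int_{\R^4}(4f+rf_r)\Delta\rho\,dx
 =\int_{\R^4}\Bigl(\tfrac32f'\rho_r^2+\tfrac14rf''\rho_r^3\Bigr)dx,\\
-\int_0^\infty\rho ff_r\,r^4dr&=4\int_{\R^4}\Phi(\rho)\,dx .
\end{align*}
Multiply the sum of these by $\frac32$ and add \eqref{first}. The terms
$rf_r|v_r|^2$ cancel, and we obtain
\[
\mathcal N(p)=\int_{\R^4}\Bigl(3f|v_r|^2-3f'J^2+\tfrac94f'\rho_r^2+6\Phi(\rho)
+rf''\rho_r\bigl(\tfrac32J^2-\tfrac18\rho_r^2\bigr)\Bigr)dx .
\]
The claim follows on substituting $J^2=\rho|v_r|^2-\frac14\rho_r^2$ in the second
term.
\end{proof}

The remaining term in the derivative of $Z_2+Z_4$ along \eqref{qeq} is
\[
2\Re\langle DLq,-ie^{-2s}Lq\rangle=2\|e^{-s}Lq\|_2^2=2\|\Delta u\|_2^2,
\]
by \eqref{shift}. With Proposition~\ref{identity}, this gives \eqref{formal}.

\section{The truncated Morawetz inequality}

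\subsection{The setup}

Let $u$ be a radial Schwartz solution of \eqref{gen} on a compact time interval
$I$. Set
\begin{equation}\label{Kdef}
\gamma=g\bigl(\|u\|_{L^\infty(I\times\R^4)}^2\bigr)\geq1,\qquad K=C_0\gamma a^2,
\end{equation}
where $C_0\geq100$ is an absolute constant to be chosen. In the cubic case,
$\gamma=1$. We introduce the symbols
\[
\psi(\zeta)=K\arctan\frac\zeta K,\qquad
\varphi(\zeta)=\frac{K^2}{K^2+1+\zeta^2},\qquad
m(\eta)=\min\{\langle\eta\rangle,K\}.
\]
The first two are analytic for $|\Im\zeta|<K$. We split $q$ into its low and high
frequencies with respect to $s$:
\[
p=\varphi(D)q,\qquad h=q-p=K^{-2}\varphi(D)Lq,\qquad v=e^{-s}p .
\]

The operator $\varphi(D)$ is convolution with $\frac{K^2}{2\kappa}e^{-\kappa|s|}$,
where $\kappa=\sqrt{K^2+1}$. This kernel is positive and has integral at most
one, so $p$ obeys the bounds \eqref{qbounds}. Furthermore, $v$ is the convolution
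of $u$ with
\begin{equation}\label{kernel}
\frac{K^2}{2\kappa}e^{-s-\kappa|s|},
\end{equation}
whose integral is $\varphi(-i)=1$. Thus $\|v\|_\infty\leq\|u\|_\infty$, the
function $v$ satisfies \eqref{class}, and $v_s=\varphi(D-i)u_s$.

The truncated Morawetz action, and the quantity that it will control, are
\[
M(t)=\langle\psi(D)Lq,q\rangle+Z_4(p),\qquad
X(t)=\|m(D)u_s\|_{L^2(\R)}.
\]
Note that
\begin{equation}\label{Xlower}
X(t)^2\geq\int_{\R^4}\frac{|\nabla u|^2}{|x|^2}\,dx .
\end{equation}
The goal of this section is to prove

\begin{proposition}[Truncated Morawetz inequality]\label{morawetz}
If $C_0$ is sufficiently large, then
\[
\int_I\Bigl(X(t)^2+\int_{\R^4}\Phi(|v|^2)\,dx\Bigr)dt
\lesssim KE+\int_I\int_{\R^4}|\mathcal R(v)|\,dx\,dt .
\]
\end{proposition}

\subsection{Control on low and high frequencies}

All estimates in this subsection and the next hold at a fixed time, and all norms
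are taken in the variable $s$. We first record the symbol bounds that we need.
For $\eta\in\R$,
\begin{gather}
|\varphi(\eta\pm i)|\sim\frac{K^2}{K^2+\eta^2},\qquad
|\varphi(\eta+i)-1|\lesssim\frac{\langle\eta\rangle^2}{K^2},\label{s1}\\
|\varphi(\eta+i)-\varphi(\eta-i)|\lesssim\frac{K^2|\eta|}{(K^2+\eta^2)^2}
\lesssim\frac{m(\eta)}{K\langle\eta\rangle},\label{s2}\\
|\psi(\eta-i)|\lesssim m(\eta),\qquad
|\psi(\eta-i)-(\eta-i)\varphi(\eta-i)|\lesssim\frac{m(\eta)\langle\eta\rangle}{K},
\label{s3}\\
-\Im\psi(\eta-i)\sim\frac{K^2}{K^2+\eta^2}.\label{s4}
\end{gather}
The bounds \eqref{s1} and \eqref{s2} follow from
$\varphi(\eta\pm i)=K^2/(K^2+\eta^2\pm2i\eta)$. For \eqref{s3}, note that on the
line $\zeta=\eta-i$ both $\psi(\zeta)$ and $\zeta\varphi(\zeta)$ are $O(K)$, and
both equal $\zeta+O(\langle\eta\rangle^3K^{-2})$ when $|\eta|\leq K$. Finally,
\eqref{s4} follows from
\[
-\Im\psi(\eta-i)=\int_0^1\Re\frac{K^2}{K^2+(\eta-i\tau)^2}\,d\tau .
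\]

\begin{lemma}\label{lowhigh}
The high frequencies obey
\begin{equation}\label{high}
\|h\|_{(0)}\lesssim K^{-2}X,\qquad\|h\|_{(1)}\lesssim K^{-1}X,\qquad
\|e^{-s}h\|_\infty\lesssim K^{-3/2}X .
\end{equation}
The low frequencies obey
\begin{equation}\label{low}
\|v_s\|_{H^1}\lesssim X,\qquad\|e^sv_s\|_2\lesssim a^{3/2},\qquad
\bigl\|e^s|v|^2\bigr\|_2+\bigl\|e^s|v_s|^2\bigr\|_2\lesssim aX .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{shift} and \eqref{Lq},
$e^{-s}h=-K^{-2}\varphi(D-i)(\partial_s+2)u_s$. By \eqref{s1}, the symbol of the
operator acting on $u_s$ is bounded by
\[
\frac{C\langle\eta\rangle}{K^2+\eta^2}
\lesssim m(\eta)\min\Bigl\{\frac1{K^2},\frac1{K\langle\eta\rangle}\Bigr\}.
\]
This gives the first two bounds in \eqref{high}. The third follows from
$\|k\|_\infty^2\lesssim\|k\|_2\|k_s\|_2$.

The first bound in \eqref{low} holds because
$\langle\eta\rangle|\varphi(\eta-i)|\lesssim m(\eta)$. The second follows from
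$e^sv_s=p_s-p$ and \eqref{qbounds}. For the last, we integrate by parts and use
$e^s|v|=|p|\lesssim a$:
\begin{align*}
\int_\R e^{2s}|v|^4ds&=-\frac12\int_\R e^{2s}\partial_s|v|^4\,ds
\lesssim a\bigl\|e^s|v|^2\bigr\|_2\|v_s\|_2,\\
\int_\R e^{2s}|v_s|^4ds&=-\Re\int_\R\bar v\,\partial_s\bigl(e^{2s}|v_s|^2v_s\bigr)ds
\lesssim a\bigl\|e^s|v_s|^2\bigr\|_2\|v_s\|_{H^1}.\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{nonlin}
We have
\begin{gather}
\|N(p)\|_{(2)}\lesssim\gamma a^2X,\label{n1}\\
\|N(q)-N(p)\|_{(0)}\lesssim\gamma a^2K^{-2}X,\qquad
\|N(q)-N(p)\|_{(1)}\lesssim\gamma a^2K^{-1}X .\label{n2}
\end{gather}
Moreover, for smooth $R$ such that $R$ and $R_s$ are $O(e^{-3|s|})$,
\begin{equation}\label{n3}
\bigl|dZ_4(p)[-ie^{-2s}R]\bigr|\lesssim\gamma a^2X\|R\|_{(0)}.
\end{equation}
\end{lemma}

\begin{proof}
Since $|u|$ and $|v|$ are at most $\|u\|_\infty$, we may use \eqref{Fder} with
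$\gamma$ in place of $g$. The function $e^{-s}N(p)=e^{2s}F(v)$ and its first two
derivatives are bounded pointwise by
\[
C\gamma e^{2s}\bigl(|v|^3+|v|^2|v_s|+|v|^2|v_{ss}|+|v||v_s|^2\bigr).
\]
By \eqref{low} and $e^s|v|\lesssim a$, each of these terms has $L^2$-norm
$O(\gamma a^2X)$. This proves \eqref{n1}.

Let $w=u-v=e^{-s}h$, so that $e^{-s}(N(q)-N(p))=e^{2s}(F(u)-F(v))$. This function
is $O(\gamma a^2|w|)$. Writing
\[
\partial_s(F(u)-F(v))=\nabla F(u)\,w_s+(\nabla F(u)-\nabla F(v))\,v_s,
\]
we see that its derivative is bounded by
\[
C\gamma a^2(|w|+|w_s|)+C\gamma a\,|w|\,e^s|v_s| .
\]
By Lemma~\ref{lowhigh}, the last expression has $L^2$-norm at most
$C\gamma(a^2K^{-1}+a^{5/2}K^{-3/2})X$. As $K\geq a$, we obtain \eqref{n2}.

Finally, $Z_4(p)=\frac32\int_\R e^{4s}f(|v|^2)\Im(\bar vv_s)\,ds$. Let $v$ move in
the direction $\beta=-ie^{-3s}R$. After one integration by parts, the derivative
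of $Z_4$ is
\[
\frac32\int_\R e^{4s}\Bigl(2f'\Re(\bar v\beta)\Im(\bar vv_s)+2f\Im(\bar\beta v_s)
-\bigl(4f+f'\partial_s|v|^2\bigr)\Im(\bar v\beta)\Bigr)ds .
\]
This is bounded by
\[
C\gamma\int_\R e^{2s}|v|^2(|v|+|v_s|)\,e^{-s}|R|\,ds .
\]
Cauchy--Schwarz and \eqref{low} now give \eqref{n3}.
\end{proof}

\subsection{The error terms}

We now prove Proposition~\ref{morawetz}. Since $\psi$ is real on $\R$, equation
\eqref{qeq} gives
\[
\frac{dM}{dt}=2\Re\bigl\langle\psi(D)Lq,-ie^{-2s}(Lq+N(q))\bigr\rangle
+dZ_4(p)[p_t].
\]
From the kernel of $\varphi(D)$ we see that
\[
p_t=-ie^{-2s}\varphi(D+2i)(Lq+N(q))=-ie^{-2s}\bigl(Lp+N(p)+R\bigr),
\]
where
\[
R=\bigl(\varphi(D+2i)-\varphi(D)\bigr)Lq+\varphi(D+2i)\bigl(N(q)-N(p)\bigr)
+\bigl(\varphi(D+2i)-1\bigr)N(p).
\]
Comparing with \eqref{Ndef} and using $DLp=D\varphi(D)Lq$, we find
\begin{equation}\label{dM}
\frac{dM}{dt}=\mathcal D+\mathcal N(p)+\mathcal E_1+\mathcal E_2+\mathcal E_3,
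\end{equation}
with
\begin{align*}
\mathcal D&=2\Re\bigl\langle\psi(D)Lq,-ie^{-2s}Lq\bigr\rangle,\\
\mathcal E_1&=2\Re\bigl\langle\psi(D)Lq,-ie^{-2s}(N(q)-N(p))\bigr\rangle,\\
\mathcal E_2&=2\Re\bigl\langle(\psi(D)-D\varphi(D))Lq,-ie^{-2s}N(p)\bigr\rangle,\\
\mathcal E_3&=dZ_4(p)[-ie^{-2s}R].
\end{align*}

Consider first the main term $\mathcal D$. By \eqref{shift}, \eqref{Lq},
Plancherel, and \eqref{s4},
\begin{equation}\label{Dlower}
\mathcal D=-2\int_\R\Im\psi(\eta-i)\,(\eta^2+4)\,|\widehat{u_s}(\eta)|^2d\eta
\sim X^2 .
\end{equation}

Next, \eqref{shift}, \eqref{Lq}, and \eqref{s3} give
\[
\|\psi(D)Lq\|_{(-1)}\lesssim X,\qquad
\|(\psi(D)-D\varphi(D))Lq\|_{(-2)}\lesssim K^{-1}X .
\]
We pair the first of these with \eqref{n2} and the second with \eqref{n1}, using
\eqref{dual}. This yields
\[
|\mathcal E_1|+|\mathcal E_2|\lesssim\gamma a^2K^{-1}X^2 .
\]

We turn to $\mathcal E_3$. Under \eqref{shift}, the operators $\varphi(D+2i)$ and
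$\varphi(D)$ become $\varphi(D+i)$ and $\varphi(D-i)$. By \eqref{s2} and
\eqref{Lq}, the first term in $R$ has $(0)$-norm $O(K^{-1}X)$. By \eqref{s1},
\eqref{n1}, and \eqref{n2}, the other two have $(0)$-norm
$O(\gamma a^2K^{-2}X)$. As $\gamma a^2\leq K$, we conclude that
$\|R\|_{(0)}\lesssim K^{-1}X$. Hence, by \eqref{n3},
\[
|\mathcal E_3|\lesssim\gamma a^2K^{-1}X^2 .
\]

By \eqref{Kdef}, the three errors together are $O(X^2/C_0)$. We fix $C_0$ so
large that they are bounded by $\frac12\mathcal D$. Since $f'\geq0$, it follows
from \eqref{dM}, \eqref{Dlower}, and Proposition~\ref{identity} that
\begin{equation}\label{mono}
\frac{dM}{dt}\geq c_1X^2+6\int_{\R^4}\Phi(|v|^2)\,dx
-\int_{\R^4}|\mathcal R(v)|\,dx
\end{equation}
for an absolute constant $c_1>0$.

It remains to bound $M$. As $|\psi|\leq\frac\pi2K$ on $\R$ and
$e^{2s}\Im(\bar vv_s)=\Im(\bar pp_s)$, the bounds \eqref{qbounds} give
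\[
|M(t)|\lesssim K\|q\|_{H^1}^2+\gamma\|p\|_\infty\|p\|_4^2\|p_s\|_2
\lesssim(K+\gamma a)E\lesssim KE .
\]
Integrating \eqref{mono} over $I$ completes the proof of
Proposition~\ref{morawetz}.\qed

\medskip

To pass from $v$ back to $u$, we will use the following consequence of
\eqref{high}:
\begin{equation}\label{uv}
\int_{\R^4}|u-v|^6dx=\int_\R e^{-2s}|h|^6ds\lesssim a^4K^{-4}X^2 .
\end{equation}

\section{Spacetime bounds}

In this section $c=0$, so that $\gamma=1$, $\mathcal R=0$, and
$\Phi(|v|^2)=\frac13|v|^6$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $u$ be a radial Schwartz solution of \eqref{nls} on a compact interval $I$.
Proposition~\ref{morawetz}, \eqref{Xlower}, and \eqref{uv} give
\begin{equation}\label{apriori}
\int_I\int_{\R^4}\Bigl(|u|^6+\frac{|\nabla u|^2}{|x|^2}\Bigr)dx\,dt
\lesssim KE\sim E(1+E)^{2/3}.
\end{equation}

Now let $u_0\in\dot H^1$ be radial, and let $I\ni0$ be a compact subinterval of
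the lifespan of the corresponding solution. Approximate $u_0$ in $\dot H^1$ by
radial Schwartz functions. By Lemma~\ref{local}, the corresponding solutions
eventually exist on $I$ and converge to $u$ in
$C^0_t\dot H^1_x\cap L^6_{t,x}$. By Fatou's lemma, $u$ satisfies
\eqref{apriori}. The bound is independent of $I$, so $u$ is global by
Lemma~\ref{local}(i), and \eqref{mainbound} holds.

For the lower bound, fix a nonzero real radial $\chi\in C^\infty_c(\R^4)$ and
take $u_0=\lambda\chi$ with $\lambda\geq1$. Then $E\sim\lambda^4$ and
$\|\chi u_0\|_2\sim\lambda$. By the local conservation of mass,
\[
\Bigl|\frac d{dt}\|\chi u\|_2^2\Bigr|\lesssim\|\chi u\|_2\|\nabla u\|_2
\lesssim\lambda^2\|\chi u\|_2 .
\]
Thus $\|\chi u(t)\|_2\gtrsim\lambda$ on a time interval of length comparable to
$\lambda^{-1}$. On that interval $\|u(t)\|_6\gtrsim\lambda$, by H\"older's
inequality. Hence $\iint|u|^6\,dx\,dt\gtrsim\lambda^5\sim E^{5/4}$.
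\end{proof}

\begin{proof}[Proof of Corollary \ref{strich}]
The bound $\||x|u\|_\infty\lesssim a$ from \eqref{qbounds} extends by density to
all radial solutions of finite energy. By H\"older's inequality and
\eqref{mainbound},
\[
\|\nabla(|u|^2u)\|_{L^2_tL^{4/3}_x}
\lesssim\||x|u\|_{L^\infty_{t,x}}\|u\|_{L^\infty_tL^4_x}
\bigl\||x|^{-1}\nabla u\bigr\|_{L^2_{t,x}}
\lesssim E^{\frac13+\frac14+\frac56}=E^{17/12}.
\]
The Strichartz bound now follows from \eqref{Str}. The same estimate on
$[T,\infty)$ and $(-\infty,-T]$ shows that $e^{-it\Delta}u(t)$ is Cauchy in
$\dot H^1$ as $t\to\pm\infty$.
\end{proof}

\section{The logarithmically supercritical equation}

In this section $0<c<\frac12$. Constants may now depend on $c$ and on an upper
bound for $\|u_0\|_{H^3}$, and hence on the mass and the energy. They do not
depend on $I$ or on $\gamma$. In particular, $a\sim1$ and $K\sim\gamma$.

Let $u$ be a radial Schwartz solution of \eqref{lognls} on a compact interval
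$I\ni0$. All spacetime norms are taken on $I\times\R^4$.

\subsection{The remainder}

The term $\mathcal R(v)$ no longer vanishes. It is harmless near the origin,
because $g$ varies slowly at large amplitudes. Away from the origin, the usual
Morawetz inequality suffices.

\begin{lemma}\label{logST}
We have
\[
\int_I\int_{\R^4}|u|^6\,dx\,dt\lesssim\gamma,\qquad
\int_I\int_{\R^4}f(|u|^2)^3\,dx\,dt\lesssim\gamma^2 .
\]
\end{lemma}

\begin{proof}
We begin with the Morawetz identity for the momentum (see \cite[\S5.1]{Visan}),
with the weight $\langle x\rangle$. On $\R^4$ we have
$\Delta\langle x\rangle\geq0$, $-\Delta\Delta\langle x\rangle\geq0$, and
$\partial_r^2\langle x\rangle=\langle x\rangle^{-3}$. Also, $\rho f\geq V$. For
radial $u$, the identity therefore gives
\[
\int_I\int_{\R^4}\frac{|\nabla u|^2}{\langle x\rangle^3}\,dx\,dt
\lesssim\sup_t\|u(t)\|_2\|\nabla u(t)\|_2\lesssim1 .
\]
In terms of $\mu(s)=\min\{e^s,e^{-s/2}\}$, this says that
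$\int_I\|\mu u_s\|_{L^2(\R)}^2dt\lesssim1$. Now
$\mu(s)\leq e^{|s-\tilde s|}\mu(\tilde s)$, and $v_s$ is the convolution of $u_s$
with \eqref{kernel}. By Young's inequality,
\begin{equation}\label{LS}
\int_I\|\mu v_s\|_{L^2(\R)}^2\,dt\lesssim1 .
\end{equation}

Next, set
\[
\theta(\rho)=\rho|g'(\rho)|+\rho^2|g''(\rho)|
\lesssim\min\{\rho,1\}\log^{c-1}(e+\rho).
\]
Since $f-\rho f'=-\rho^2g'$ and $f''=2g'+\rho g''$,
\[
|\mathcal R(v)|\lesssim\theta(|v|^2)\bigl(|v|^2|v_r|^2+r|v||v_r|^3\bigr).
\]
Put $b=\theta(|v|^2)e^s|v|$ and recall that $e^s|v|\lesssim1$. For every $s$ we
have $b\lesssim e^{3s}|v|^3e^{-2s}\lesssim e^{-2s}$. For $s\leq-1$ we have
$b\lesssim e^{s/2}+|s|^{c-1}$, as one sees by separating the cases
$|v|\leq e^{-s/2}$ and $|v|>e^{-s/2}$. Consequently, for every $\eps>0$,
\[
b\leq\eps+C_\eps\mu .
\]
Passing to the variable $s$ and using \eqref{low}, we obtain
\begin{align*}
\int_{\R^4}|\mathcal R(v)|\,dx
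&\lesssim\int_\R b\bigl(|v_s|^2+e^s|v_s|^3\bigr)ds\\
&\lesssim\|bv_s\|_2\bigl(\|v_s\|_2+\|e^sv_s\|_2\|v_s\|_\infty\bigr)
\lesssim\eps X^2+C_\eps X\|\mu v_s\|_2 .
\end{align*}
We insert this into Proposition~\ref{morawetz}, take $\eps$ small, and use
Cauchy--Schwarz and \eqref{LS}. The result is
\begin{equation}\label{logM}
\int_I\Bigl(X^2+\int_{\R^4}\Phi(|v|^2)\,dx\Bigr)dt\lesssim\gamma .
\end{equation}

Finally, $f'\geq g$ and $g(\rho/2)\sim g(\rho)$, so
$\Phi(\rho)\gtrsim\rho^3g(\rho)^2$. Separating the cases $|u|\leq2|v|$ and
$|u|>2|v|$, we get
\[
|u|^6\lesssim\Phi(|v|^2)+|u-v|^6,\qquad
f(|u|^2)^3\lesssim\gamma\,\Phi(|v|^2)+\gamma^3|u-v|^6 .
\]
The lemma follows from \eqref{logM}, \eqref{uv}, and $K\sim\gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{logthm}}

We first estimate two derivatives. The function $w=u_t$ satisfies
\[
|iw_t+\Delta w|\lesssim f(|u|^2)|w|,\qquad\|w(0)\|_2\lesssim1 .
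\]
By Lemma~\ref{logST}, we can divide $I$ into $O(\gamma^2)$ subintervals on each
of which $\|f(|u|^2)\|_{L^3_{t,x}}$ is less than a small constant. By \eqref{Str}
and H\"older's inequality, $\|w(t)\|_2$ grows by at most a constant factor on
each subinterval. Hence $\|u_t\|_{L^\infty_tL^2_x}\leq e^{C\gamma^2}$. Moreover,
\[
\Re\int_{\R^4}(-\Delta\bar u)F(u)\,dx
=\int_{\R^4}\Bigl(f(|u|^2)|\nabla u|^2
+\tfrac12f'(|u|^2)\bigl|\nabla|u|^2\bigr|^2\Bigr)dx\geq0,
\]
so the equation gives $\|\Delta u\|_2\leq\|u_t\|_2$. By conservation of mass,
\begin{equation}\label{H2}
\|u\|_{L^\infty_tH^2_x}\leq e^{C\gamma^2}.
\end{equation}

For three derivatives, a cruder bound will do. By \eqref{Fder} and the
Gagliardo--Nirenberg inequality,
\begin{equation}\label{moser}
\|\nabla^kF(u)\|_{L^{3/2}_x}\lesssim\gamma\|u\|_{L^6_x}^2\|\nabla^ku\|_{L^3_x},
\qquad0\leq k\leq3 .
\end{equation}
By Lemma~\ref{logST}, we can divide $I$ into $O(\gamma^4)$ subintervals on each
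of which $\gamma\|u\|_{L^6_{t,x}}^2$ is small. Applying \eqref{Str} on each of
them, we obtain
\begin{equation}\label{H3}
\|u\|_{L^\infty_tH^3_x}+\|u\|_{L^3_tW^{3,3}_x}\leq e^{C\gamma^4}.
\end{equation}

We combine these bounds through the logarithmic Sobolev inequality (compare
\cite{BG})
\[
\|u\|_{L^\infty(\R^4)}\lesssim(1+\|u\|_{H^2})\log(2+\|u\|_{H^3}),
\]
which follows from Bernstein's inequality on splitting the frequencies at
$2+\|u\|_{H^3}$. By \eqref{H2} and \eqref{H3}, we have
$\|u\|_{L^\infty_{t,x}}\lesssim\gamma^4e^{C\gamma^2}$. Recalling the definition
of $\gamma$, we arrive at
\[
\gamma=\log^c\bigl(e+\|u\|_{L^\infty_{t,x}}^2\bigr)\lesssim\gamma^{2c}.
\]
As $2c<1$, this forces $\gamma\lesssim1$.

Thus the norms in Lemma~\ref{logST} and \eqref{H3} are bounded independently of
$I$, in terms of $c$ and $\|u_0\|_{H^3}$ only. By Lemma~\ref{local}(ii), radial
Schwartz data give global solutions. Approximating a radial $u_0\in H^3$ by such
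data, and using Lemma~\ref{local}(ii) and Fatou's lemma, we obtain a global
solution with the same bounds. Finally, \eqref{moser} shows that
$F(u)\in L^{3/2}_tW^{3,3/2}_x(\R\times\R^4)$. By \eqref{Str}, $e^{-it\Delta}u(t)$
converges in $H^3$ as $t\to\pm\infty$.\qed

\end{document}
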